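\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\kernel}{\operatorname{Ker}}
\newcommand{\coker}{\operatorname{Coker}}
\newcommand{\GL}{\operatorname{GL}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Bounded Betti numbers are eventually periodic]{Bounded Betti numbers over a local ring are eventually periodic}
\author{Claude}
\date{Autonomous unpublished manuscript}

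\begin{abstract}
Let $R$ be a commutative noetherian local ring and $M$ a finitely
generated $R$-module. Prompted by a conjecture of Eisenbud and a
question of Ramras, we consider modules whose Betti numbers do not
tend to infinity. We prove, with no hypothesis on $R$, that the Betti
sequence of such a module is eventually periodic, so that its
Poincar\'e series is rational. The proof rests on a real-valued
substitute for the common denominator of the Poincar\'e series over a
Golod ring. For artinian algebras over an algebraically closed field
we deduce that every bounded resolution is eventually a specialization
of one that is periodic up to an endomorphism of the field of scalars.
\end{abstract}

\maketitle

\section{Introduction}

In what follows $(R,\m,k)$ is a commutative noetherian local ring of
embedding dimension $e$, and $K$ is the Koszul complex on a minimal
set of generators of $\m$. Modules over $R$ are finitely generated.
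For a module $M$ we write $\Omega^nM$ for its $n$th syzygy,
$\beta_n(M)=\dim_k\Tor^R_n(M,k)$ for its $n$th Betti number, and
$P_M(t)=\sum_{n\geq0}\beta_n(M)t^n$ for its Poincar\'e series. The
ring is Golod when Serre's coefficientwise bound
\begin{equation}\label{Serre}
P_k(t)\leq\frac{(1+t)^e}{1-\sum_{i>0}\dim_kH_i(K)\,t^{i+1}}
\end{equation}
is attained. Ahangari Maleki \cite{AM} constructs many such rings from
powers of ideals and from Koszul ideals. One reason to look for them
is that over a Golod ring the Betti sequences of all modules
eventually satisfy one and the same linear recurrence, see
\cite{Av94}. Over a general ring even $P_k(t)$ can be irrational, by a
theorem of Anick \cite{An}. It is then natural to ask for conditions
on the module, rather than on the ring, that force regular behavior.

The simplest condition is that the Betti numbers be bounded. Eisenbud
\cite{E} proved in 1980 that over a complete intersection the minimal
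resolution of such a module is eventually periodic of period $2$, and
he conjectured the same for all local rings. Gasharov and Peeva
\cite{GP} disproved the conjecture by means of non-periodic
resolutions with constant Betti numbers. Their examples do not affect
the numerical form of the problem. This goes back to Ramras
\cite{Ra}, who asked whether a Betti sequence that does not tend to
infinity must be eventually constant; see also
\cite[Section 4.3]{Av} and \cite{MP}. Bounded Betti sequences are
known to be eventually constant when $\m^3=0$ \cite{Les}, over rings
of small codepth or small multiplicity \cite{Av89,GP}, over Golod and
generalized Golod rings \cite{Pe,Su}, and for modules of finite
complete intersection dimension \cite{AGP}. Each of these results uses
special structure of the ring or of the module. To our knowledge it
was not known in general that a bounded Betti sequence satisfies any
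linear recurrence at all. Our main result is the following.

\begin{thm}\label{main}
Let $R$ be any local ring and let $M$ be an $R$-module with
$\liminf_n\beta_n(M)<\infty$. Then there is an integer $p\geq1$ such
that
\[
\beta_{n+p}(M)=\beta_n(M)\quad\text{for all } n\gg0 .
\]
In particular, $(1-t^p)P_M(t)$ is a polynomial.
\end{thm}

Thus every Betti sequence either tends to infinity or is eventually
periodic. This is the dichotomy proposed by Ramras, with ``periodic''
in place of ``constant''; we make no assertion about the value of the
period.

The resolutions in \cite{GP} fail to be periodic because the $n$th
differential involves the $n$th power of a scalar. Theorem \ref{main}
implies that, over artinian algebras, Eisenbud's conjecture becomes
true once a twist of this kind is allowed.

\begin{thm}\label{twist}
Let $R$ be a finite dimensional local algebra over an algebraically
closed field $k$, and let $M$ have bounded Betti numbers. Then there
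are a $k$-algebra $D$ which is a domain, an injective $k$-algebra
endomorphism $\sigma$ of $D$, an integer $q\geq1$, and matrices
$d_1,d_2,\ldots$ with entries in $\m\otimes_kD$, with the following
properties:
\begin{enumerate}
\item $d_{i+q}=\sigma(d_i)$ for all $i\geq1$.
\item The $d_i$ form a minimal free resolution over $R\otimes_kk'$,
where $k'$ is the field of fractions of $D$.
\item Some $k$-algebra homomorphism $D\to k$ takes the $d_i$ to the
minimal free resolution of a syzygy of $M$.
\end{enumerate}
\end{thm}

The proof of Theorem \ref{main} has two independent parts. In Section
2 we write Poincar\'e series as quotients of real functions that
satisfy a Lipschitz condition at $t=1$. The outcome is that, when the
Betti numbers of $M$ are bounded, the differences
$P_{\Omega^mM}(t)-P_{\Omega^nM}(t)$ are bounded on $[0,1)$, uniformly
in $m$ and $n$; see Theorem \ref{uniform}. In Section 3 we use
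semicontinuity to show that a tail of the Betti sequence lies above a
periodic sequence, and that arbitrarily long stretches of the latter
occur in the former. The two statements are combined in Section 4,
where we also treat Bass numbers and graded Betti tables.

Semicontinuity alone does not suffice. It applies equally to the
lengths of $\Tor^R_n(M,N)$ over an artinian ring, and to Betti numbers
over noncommutative finite dimensional algebras, and both can be
bounded without being eventually periodic; see Example \ref{Lech}. The
extra input is the tensor product of minimal complexes, on which all
of Section 2 depends.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Length functions and denominators of Poincar\'e series}

By a \emph{minimal complex} we mean a complex $G$ of finitely
generated free $R$-modules with $\partial G\subseteq\m G$ and $G_i=0$
for $i\ll0$. It is \emph{finite} if also $G_i=0$ for $i\gg0$. We set
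$P_G(t)=\sum_i(\rank G_i)t^i$ and $(\Sigma^{-n}G)_i=G_{n+i}$. The
subcomplex of $G$ formed by the terms of degree less than $n$ is
denoted by $G_{<n}$, and $G_{\geq n}=G/G_{<n}$. Unadorned tensor
products are over $R$. If $E$ and $G$ are minimal complexes, then so
is $E\otimes G\cong G\otimes E$, and $P_{E\otimes G}=P_EP_G$.

Let $\chi$ be a function from minimal complexes to $[0,\infty)$, and
put $\chi_i(G)=\chi(\Sigma^{-i}G)$. We call $\chi$ a \emph{length
function} if the following conditions hold:
\begin{enumerate}
\item[$(L1)$] $\chi$ takes the same value on isomorphic complexes;
\item[$(L2)$] for each exact sequence $0\to G'\to G\to G''\to0$ of
minimal complexes, each term of the sequence
\[
\ldots,\ \chi_{i+1}(G''),\ \chi_i(G'),\ \chi_i(G),\ \chi_i(G''),\
\chi_{i-1}(G'),\ \ldots
\]
is at most the sum of its two neighbors;
\item[$(L3)$] $\chi_i(G)=0$ whenever $G_j=0$ for all $j\leq i$.
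\end{enumerate}
This is a variant of the cohomological length functions of Krause
\cite{Kr} and of the rank functions of Chuang and Lazarev \cite{CL};
no result on those notions is needed here. We say that $\chi$ has
\emph{width} $w\geq 0$ if $\chi_i(R)=0$ for all $i>w$, and we then set
$\|\chi\|=\sum_{i=0}^w\chi_i(R)$. The basic example is
\[
\kappa(G)=\dim_kH_0(K\otimes G),
\]
which has width $e$. If $\chi$ is a length function and $E$ is a
minimal complex with $E_i=0$ for $i<0$, then
$\chi^E(G)=\chi(E\otimes G)$ defines another length function.

Two inequalities will be used repeatedly. Let $E$ and $G$ be minimal
complexes. The subcomplexes $E_{<j}\otimes G$ filter $E\otimes G$, and
the successive quotients are direct sums of shifts of $G$. For fixed
$i$ we have $\chi_i(E_{\geq j}\otimes G)=0$ when $j\gg0$, by $(L3)$.
Hence $(L2)$ gives
\begin{equation}\label{tensor}
\chi_i(E\otimes G)\leq\sum_j(\rank E_j)\,\chi_{i-j}(G).
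\end{equation}
If $\chi$ has width $w$, then \eqref{tensor}, applied to
$G_{<n}\otimes R$, shows that $\chi_i(G_{<n})=0$ for $i\geq n+w$. By
$(L2)$ it follows that
\begin{equation}\label{trunc}
\chi_{n+i}(G_{\geq n})\leq\chi_{n+i}(G)\quad\text{for all } i>w .
\end{equation}

For a real number $0<t\leq1$ we define
\[
h_\chi(G;t)=\sum_i\chi_i(G)t^i
\qquad\text{and}\qquad
\phi_\chi(t)=\inf_G\frac{h_\chi(G;t)}{P_G(t)},
\]
where the infimum runs over all nonzero finite minimal complexes.
Taking $G=R$ shows that $\phi_\chi(t)\leq\|\chi\|$ when $\chi$ has
finite width. From \eqref{tensor} we get
\begin{equation}\label{submult}
h_\chi(E\otimes G;t)\leq P_E(t)\,h_\chi(G;t).
\end{equation}
The first lemma says that $\phi_\chi$ serves as a common denominator
for Poincar\'e series.

\begin{lem}\label{denominator}
Let $\chi$ be a length function of finite width, and let $E\neq0$ be a
minimal complex with $E_i=0$ for $i<0$. If $0<t\leq1$ and
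$P_E(t)<\infty$, then
\[
\phi_{\chi^E}(t)=P_E(t)\,\phi_\chi(t).
\]
\end{lem}

\begin{proof}
The inequality ``$\leq$'' follows from \eqref{submult}. For the
converse, let $G\neq0$ be a finite minimal complex and set
$C=E\otimes G$. For $n\gg0$ the finite complex $C_{<n}$ is nonzero.
Using $(L2)$ and \eqref{submult} we obtain
\[
\phi_\chi(t)P_{C_{<n}}(t)\leq h_\chi(C_{<n};t)
\leq h_\chi(C;t)+t^{-1}\|\chi\|\,P_{C_{\geq n}}(t).
\]
Since $P_C(t)<\infty$, the last term tends to $0$ as $n\to\infty$.
Therefore $\phi_\chi(t)P_E(t)P_G(t)\leq h_{\chi^E}(G;t)$.
\end{proof}

The next two lemmas are proved by averaging over all truncations of a
finite complex. It is essential that the constant in the first of them
depends only on $w$ and $\|\chi\|$.

\begin{lem}\label{Lipschitz}
Let $\chi$ be a length function of width $w$. Then for $0<t<1$ one has
\[
|\phi_\chi(t)-\phi_\chi(1)|\leq(w+1)\,\|\chi\|\,\frac{1-t}{t}.
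\]
\end{lem}

\begin{proof}
Let $G\neq0$ be a finite minimal complex and write $r_j=\rank G_j$.
Below, the index $n$ runs over $\ZZ$.

We first consider the complexes $G_{\geq n}$. We have
\begin{equation}\label{average}
\sum_nt^{-n}P_{G_{\geq n}}(t)=\sum_jr_j\sum_{n\leq j}t^{j-n}
=\frac{P_G(1)}{1-t}.
\end{equation}
The number $\chi_i(G_{\geq n})$ is zero for $i<n$, and is at most
$\chi_i(G)+\chi_{i-1}(G_{<n})$ for $i\geq n$. With \eqref{tensor} this
yields
\begin{align*}
\sum_nt^{-n}h_\chi(G_{\geq n};t)
&\leq\frac{h_\chi(G;1)}{1-t}+\sum_{j<n\leq i}r_j\,\chi_{i-1-j}(R)\\
&\leq\frac{h_\chi(G;1)}{1-t}+(w+1)\|\chi\|P_G(1).
\end{align*}
The second line holds because at most $w+1$ integers $n$ satisfy
$j<n\leq i$ when $i-1-j\leq w$. The left-hand side is at least
$\phi_\chi(t)$ times \eqref{average}. Dividing by \eqref{average} and
taking the infimum over $G$, we get
\[
\phi_\chi(t)\leq\phi_\chi(1)+(w+1)\|\chi\|(1-t).
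\]

We now consider the complexes $G_{<n}$. Here
$\sum_nt^nP_{G_{<n}}(1)=tP_G(t)/(1-t)$. For $i<n$ we use
$\chi_i(G_{<n})\leq\chi_i(G)+\chi_{i+1}(G_{\geq n})$. The last term
vanishes for $i<n-1$, and is at most $r_n\chi_0(R)$ for $i=n-1$. For
$i\geq n$ we use \eqref{tensor}. Thus
\[
h_\chi(G_{<n};1)\leq\sum_{i<n}\chi_i(G)+r_n\chi_0(R)
+\sum_{i\geq n}\sum_{j<n}r_j\,\chi_{i-j}(R).
\]
Multiply by $t^n$ and sum over $n$. A nonzero term $r_j\chi_{i-j}(R)$
occurs for at most $w$ values of $n$, and each of them has
$t^n\leq t^j$. Hence
\[
\phi_\chi(1)\,\frac{tP_G(t)}{1-t}
\leq\sum_nt^nh_\chi(G_{<n};1)
\leq\frac{t\,h_\chi(G;t)}{1-t}+(w+1)\|\chi\|P_G(t).
\]
It follows that $\phi_\chi(1)\leq\phi_\chi(t)+(w+1)\|\chi\|(1-t)/t$.
\end{proof}

The following lemma allows us to cancel a common factor $1-t$ from the
numerator and the denominator of a Poincar\'e series.

\begin{lem}\label{division}
Let $\chi$ be a length function and let $F$ be a minimal complex with
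$F_i=0$ for $i<0$. Assume that $\chi$ and $\chi^F$ have width $w$ and
that $\phi_\chi(1)=\phi_{\chi^F}(1)=0$. Then there is a length
function $\psi$ with the following properties:
\begin{enumerate}
\item $\psi$ and $\psi^F$ have width $w$.
\item $\psi_i(R)\leq\sum_{a\leq i}\chi_a(R)$ for all $i$.
\item $\phi_\psi(t)\geq\phi_\chi(t)/(1-t)$ for $0<t<1$.
\end{enumerate}
\end{lem}

\begin{proof}
For each integer $\nu\geq1$ there is a nonzero finite minimal complex
$G=G(\nu)$ such that
\begin{equation}\label{small}
h_\chi(G;1)\leq P_G(1)/\nu
\qquad\text{and}\qquad
h_{\chi^F}(G;1)\leq P_G(1)/\nu .
\end{equation}
Indeed, by hypothesis each inequality is satisfied by some complex,
and by \eqref{submult} the tensor product of the two complexes
satisfies both. For a minimal complex $E$ set
\[
\psi^{(\nu)}_i(E)=\frac1{P_G(1)}\sum_{n\in\ZZ}
\chi_{n+i}(G_{\geq n}\otimes E).
\]
By \eqref{tensor} we have
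\begin{equation}\label{dominate}
\psi^{(\nu)}_i(E)\leq\frac1{P_G(1)}\sum_{j}\sum_{n\leq j}
(\rank G_j)\,\chi_{n+i-j}(E)=\sum_{a\leq i}\chi_a(E).
\end{equation}
The right-hand side is finite by $(L3)$ and does not depend on $\nu$.
Fix a nonprincipal ultrafilter on the positive integers, and let
$\psi(E)$ be the limit of $\psi_0^{(\nu)}(E)$ along it. Then
$\psi_i(E)$ is the limit of $\psi^{(\nu)}_i(E)$. Conditions
$(L1)$--$(L3)$ hold for each function
$E\mapsto\chi_n(G_{\geq n}\otimes E)$, and they are preserved by
positive linear combinations and by limits. So $\psi$ is a length
function, and (2) follows from \eqref{dominate}.

Let $i>w$. From \eqref{trunc} and \eqref{small} we get
$\psi_i^{(\nu)}(R)\leq1/\nu$. The same two inequalities for $\chi^F$
give $\psi_i^{(\nu)}(F)\leq1/\nu$. This proves (1).

Finally, let $E$ be a finite minimal complex and let $0<t<1$. By the
definition of $\phi_\chi$ and by \eqref{average},
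\[
\sum_i\psi_i^{(\nu)}(E)t^i
=\frac1{P_G(1)}\sum_nt^{-n}h_\chi(G_{\geq n}\otimes E;t)
\geq\frac{\phi_\chi(t)P_E(t)}{1-t}.
\]
The series on the left converges uniformly in $\nu$, by
\eqref{dominate}. We may therefore pass to the limit term by term, and
this gives (3).
\end{proof}

\begin{prop}\label{lowest}
Let $M$ be a module of infinite projective dimension with bounded
Betti numbers, and let $F$ be its minimal free resolution. Then there
is a length function $\chi$ such that $\chi$ and $\chi^F$ have width
$e$, and
\[
\phi_\chi(1)=0<\phi_{\chi^F}(1).
\]
\end{prop}

\begin{proof}
Call $\chi$ admissible if $\chi$ and $\chi^F$ have width $e$. The
function $\kappa$ is admissible, since
$H(K\otimes F)\cong H(K\otimes M)$. For an admissible $\chi$ and
$t<1$, Lemma \ref{denominator} gives
$\phi_\chi(t)\leq\|\chi^F\|/P_M(t)$. This tends to $0$ as $t\to1$, so
$\phi_\chi(1)=0$ by Lemma \ref{Lipschitz}.

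Suppose that $\phi_{\chi^F}(1)=0$ for every admissible $\chi$.
Starting from $\chi^{(0)}=\kappa$ and applying Lemma \ref{division}
repeatedly, we obtain admissible functions $\chi^{(j)}$, $j\geq0$,
with
\[
\chi^{(j)}_i(R)\leq\binom{i+j}{j}\|\kappa\|
\qquad\text{and}\qquad
\phi_{\chi^{(j)}}(t)\geq\frac{\phi_\kappa(t)}{(1-t)^j}.
\]
They all have width $e$, so $\|\chi^{(j)}\|$ grows at most
polynomially in $j$. As $\phi_{\chi^{(j)}}(t)\leq\|\chi^{(j)}\|$, we
conclude that $\phi_\kappa(t)=0$ for all $0<t<1$.

Now let $E$ be the minimal free resolution of $k$. For each finite
minimal complex $G$ we have $h_{\kappa^E}(G;t)=(1+t)^eP_G(t)$, because
$K\otimes k\otimes G$ has zero differential. By \eqref{Serre} the
series $P_k(t)$ converges for small $t>0$. For such $t$, Lemma
\ref{denominator} gives $P_k(t)\phi_\kappa(t)=(1+t)^e\neq0$, a
contradiction.
\end{proof}

We can now prove the main result of this section.

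\begin{thm}\label{uniform}
Let $M$ be a module with bounded Betti numbers. Then there is a
constant $C$ such that
\[
|P_{\Omega^mM}(t)-P_{\Omega^nM}(t)|\leq C
\quad\text{for all } m,n\geq0 \text{ and all } 0\leq t<1 .
\]
\end{thm}

\begin{proof}
We may assume that $M$ has infinite projective dimension. Let $b$ be a
bound for its Betti numbers, and take $F$ and $\chi$ as in Proposition
\ref{lowest}. Write $P_n=P_{\Omega^nM}$, and let
$F(n)=\Sigma^{-n}F_{\geq n}$ be the minimal free resolution of
$\Omega^nM$.

The number $\chi_i^{F(n)}(R)=\chi_{n+i}(F_{\geq n})$ is zero for
$i>e$, by \eqref{trunc} and because $\chi^F$ has width $e$. For all
$i$ it is at most $b\|\chi\|$, by \eqref{tensor}. So each
$\chi^{F(n)}$ has width $e$ and satisfies
$\|\chi^{F(n)}\|\leq(e+1)b\|\chi\|$. Put $a_n=\phi_{\chi^{F(n)}}(1)$
and $L=2(e+1)^2b\|\chi\|$. Lemmas \ref{denominator} and
\ref{Lipschitz} give
\begin{equation}\label{close}
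|\phi_\chi(t)P_n(t)-a_n|\leq L(1-t)
\quad\text{for all } n\geq0 \text{ and } \tfrac12\leq t<1 .
\end{equation}
The series $P_0(t)-t^nP_n(t)$ is a polynomial, and
$\phi_\chi(t)\to0$ as $t\to1$. Hence \eqref{close} implies
$a_n=a_0$ for all $n$. By the choice of $\chi$ we have $a_0>0$.

Choose $t_0\in[\frac12,1)$ with $L(1-t_0)\leq a_0/2$. For
$t_0\leq t<1$ we obtain from \eqref{close} that
\[
\phi_\chi(t)\geq\frac{a_0}{2P_0(t)}\geq\frac{a_0(1-t)}{2b},
\]
and then, again from \eqref{close}, that
\[
|P_m(t)-P_n(t)|\leq\frac{2L(1-t)}{\phi_\chi(t)}\leq\frac{4Lb}{a_0}.
\]
For $t\leq t_0$ all the numbers $P_n(t)$ lie between $0$ and
$b/(1-t_0)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Semicontinuity of Betti numbers}

In this section we regard the syzygies of a module as points of a
noetherian space. A function $f$ from a topological space to
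$\NN=\{0,1,2,\ldots\}$ is \emph{upper semicontinuous} if all the sets
$\{f\leq c\}$ are open. Over a finite dimensional algebra one could
use varieties of modules. To cover rings of positive dimension and of
mixed characteristic, we pass to DG modules over a DG $k$-algebra.
For the standard facts on DG algebra resolutions we refer to
\cite{Av}.

\begin{prop}\label{space}
For each integer $b$ there are a noetherian topological space
$\mathcal V$ and upper semicontinuous functions
$f_i\colon\mathcal V\to\NN$, $i\geq0$, with the following property. If
$N$ is an $R$-module with $\beta_i(N)\leq b$ for $0\leq i\leq e$, then
there is a point $x\in\mathcal V$ with $f_i(x)=\beta_i(N)$ for all
$i\geq0$.
\end{prop}

\begin{proof}
Completion does not change Betti numbers, so we may assume that $R$ is
a quotient of a regular local ring $Q$ of dimension $e$. Let $A\to R$
be a DG algebra resolution over $Q$ with $A_0=Q$ and with each $A_i$
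free of finite rank. Then $B=k\otimes_QA$ is a DG $k$-algebra with
$B_0=k$ and $\dim_kB_i<\infty$ for all $i$.

Let $N$ be as in the statement, and let $U\to N$ be a minimal semifree
resolution over $A$. Then $R\otimes_AU$ is a minimal free resolution
of $N$ over $R$, so $U$ has $\beta_i(N)$ basis elements of degree $i$.
The DG $B$-module $V=k\otimes_QU$ is semifree, and $k\otimes_BV$ has
zero differential. Therefore $\dim_k\Tor_i^B(k,V)=\beta_i(N)$.
Moreover $H_i(V)=\Tor_i^Q(k,N)=0$ for $i>e$. Hence $V$ is
quasi-isomorphic to its quotient DG module
$W=V/(V_{>e}+\partial V_{e+1})$. This module is concentrated in
degrees $0,\ldots,e$, and its dimension is at most
$c=b(e+1)\dim_kB_{\leq e}$.

Up to isomorphism there are finitely many graded vector spaces of
dimension at most $c$ that are concentrated in degrees $0,\ldots,e$. A
DG $B$-module structure on one of them is given by a differential and
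by the action of $B_{\leq e}$. So these structures form a subset of a
finite dimensional $k$-vector space, and we give it the Zariski
topology. Let $\mathcal V$ be the disjoint union of these finitely
many spaces, and for $W\in\mathcal V$ set
$f_i(W)=\dim_k\Tor^B_i(k,W)$. This Tor is the homology of the bar
complex $\bigoplus_{j\geq0}(\Sigma B_{>0})^{\otimes_k j}\otimes_kW$.
The bar complex is finite dimensional in each degree, and its
differential depends polynomially on the structure of $W$. Hence $f_i$
is upper semicontinuous.
\end{proof}

We also need a bound on the ratio of consecutive Betti numbers. Such
bounds belong to the growth problems of \cite[Section 4.3]{Av}, on
which see also \cite{Ki}. We claim no novelty for the next lemma, and
include its short proof.

\begin{lem}\label{ratio}
There is a constant $\lambda\geq1$ such that
$\beta_{n+1}(M)\leq\lambda\,\beta_n(M)$ for all modules $M$ and all
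$n\geq e$.
\end{lem}

\begin{proof}
By a lemma of Serre \cite[Lemma 4.1.6]{Av}, for $s\gg0$ the subcomplex
$J\subseteq K$ with $J_i=\m^{s-i}K_i$ is exact. Set
$\overline K=K/J$, and let $\lambda$ be the length of
$\overline K_0=R/\m^s$. Let $F$ be the minimal free resolution of $M$.
For $n\geq e$ we have
$H_{n+1}(F\otimes\overline K)\cong H_{n+1}(M\otimes K)=0$.

An element of the kernel of
$F_{n+1}\otimes\overline K_0\to F_n\otimes\overline K_0$ is a cycle of
$F\otimes\overline K$. It is therefore a boundary, and so lies in
$\m(F_{n+1}\otimes\overline K_0)$. Thus the image of this map has
length at least $\beta_{n+1}(M)$, while its target has length
$\lambda\beta_n(M)$.
\end{proof}

\begin{prop}\label{bounded}
If $\liminf_n\beta_n(M)<\infty$, then the Betti numbers of $M$ are
bounded.
\end{prop}

\begin{proof}
Choose $a$ such that the set $S=\{n\geq e:\beta_n(M)\leq a\}$ is
infinite, and apply Proposition \ref{space} with $b=\lambda^ea$. By
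Lemma \ref{ratio}, for each $n\in S$ there is a point
$x_n\in\mathcal V$ with $f_i(x_n)=\beta_{n+i}(M)$ for all $i\geq0$.
The open sets $O_r=\bigcup_{i=1}^r\{f_i\leq a\}$ form an ascending
chain, which stabilizes at some $O_r$. Since $S$ is infinite, every
$x_n$ lies in some member of the chain, and hence in $O_r$. So
consecutive elements of $S$ differ by at most $r$. Lemma \ref{ratio}
now gives $\beta_n(M)\leq\lambda^ra$ for all $n\geq\min S$.
\end{proof}

By a \emph{progression} we mean a set $n_0+p\NN$ with $n_0\in\NN$ and
$p\geq1$. The following observation is familiar from dynamics on
noetherian spaces; compare \cite{BGT} and \cite{Gi}.

\begin{lem}\label{progression}
Let $\NN$ carry a noetherian topology for which the map
$n\mapsto n+1$ is continuous. Then there is a progression $T$ which is
irreducible as a subspace, and such that every progression contained
in $T$ is dense in $T$.
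\end{lem}

\begin{proof}
Choose a progression $T=n_0+p\NN$ whose closure $Y$ is minimal among
the closures of progressions. Then every progression contained in $T$
is dense in $Y$. In particular, the continuous map $\tau(n)=n+p$ sends
$Y$ into itself with dense image. Let $Y_1,\ldots,Y_r$ be the
irreducible components of $Y$. The $r$ irreducible closed sets
$\overline{\tau(Y_i)}$ cover $Y$, so they are the components in some
order. Hence a power $\tau^q$ maps each component into itself. A
component that contains $n_0$ then contains $n_0+pq\NN$, and so equals
$Y$. Thus $Y$ is irreducible, and so is its dense subset $T$.
\end{proof}

\begin{prop}\label{minorant}
Let $M$ be a module with bounded Betti numbers. Then there are an
integer $n_0\geq 0$ and a periodic sequence of integers
$(\gamma_i)_{i\geq0}$ such that the following hold:
\begin{enumerate}
\item $\beta_{n_0+i}(M)\geq\gamma_i$ for all $i\geq0$.
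\item For each $r$ there is an $m\geq0$ with $\beta_{m+i}(M)=\gamma_i$
for $0\leq i\leq r$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\beta_n=\beta_n(M)$. Give $\NN$ the coarsest topology for which
all the functions $n\mapsto\beta_{n+i}$, $i\geq0$, are upper
semicontinuous. The map $n\mapsto n+1$ is continuous. By Proposition
\ref{space} there are points $x_n\in\mathcal V$ with
$f_i(x_n)=\beta_{n+i}$. Our topology is coarser than the one induced
by the map $n\mapsto x_n$, and so it is noetherian.

Take $T=n_0+p\NN$ as in Lemma \ref{progression}, and set
$\gamma_i=\min\{\beta_{n+i}:n\in T\}$. Then (1) is clear. The set
$O_i=\{n\in T:\beta_{n+i}=\gamma_i\}$ is nonempty and open in $T$. It
meets the dense subset $T+p$, which shows that
$\gamma_{i+p}=\gamma_i$. As $T$ is irreducible, the intersection
$O_0\cap\cdots\cap O_r$ is nonempty. This is (2).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
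\section{Periodicity of bounded resolutions}

Proposition \ref{minorant} leaves open the possibility that the Betti
numbers exceed the periodic sequence infinitely often. Theorem
\ref{uniform} rules this out.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{bounded} the Betti numbers of $M$ are bounded.
Take $C$ as in Theorem \ref{uniform}, and $n_0$ and $(\gamma_i)$ as in
Proposition \ref{minorant}. For each $r$ choose $m_r$ such that
$\beta_{m_r+i}(M)=\gamma_i$ for $0\leq i\leq r$.

Fix $0<t<1$. Since the Betti numbers are bounded,
$P_{\Omega^{m_r}M}(t)$ tends to $\sum_i\gamma_it^i$ as $r\to\infty$.
Theorem \ref{uniform} therefore gives
\[
\sum_{i\geq0}\bigl(\beta_{n_0+i}(M)-\gamma_i\bigr)t^i
=\lim_{r\to\infty}\bigl(P_{\Omega^{n_0}M}(t)-P_{\Omega^{m_r}M}(t)\bigr)
\leq C .
\]
The coefficients on the left are nonnegative integers. Letting
$t\to1$, we see that at most $C$ of them are nonzero. So
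$\beta_{n_0+i}(M)=\gamma_i$ for all $i\gg0$.
\end{proof}

The same dichotomy holds for the Bass numbers
$\mu^n(M)=\dim_k\Ext^n_R(k,M)$.

\begin{cor}
The Bass numbers of any $R$-module $M$ either tend to infinity or are
eventually periodic.
\end{cor}

\begin{proof}
We may assume that $R$ is complete. Let $\omega$ be a normalized
dualizing complex. The complex $\mathrm{RHom}_R(M,\omega)$ has bounded
and finitely generated homology, and its minimal free resolution $G$
satisfies $\rank G_n=\mu^n(M)$; see \cite{Fo}. For $s\gg0$ the complex
$\Sigma^{-s}G_{\geq s}$ is the minimal free resolution of a module, and
Theorem \ref{main} applies to that module.
\end{proof}

Let now $R$ be a standard graded $k$-algebra and $M$ a graded module,
and write $\beta_{n,j}(M)=\dim_k\Tor_n^R(M,k)_j$. The $j$th row of the
Betti table of $M$ is the sequence $(\beta_{n,n+j}(M))_{n\geq0}$, and
$M$ has finite regularity if only finitely many rows are nonzero. Over
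a Koszul algebra this is true of every graded module \cite{AE}.

\begin{cor}
Let $M$ be a graded module of finite regularity whose Betti numbers do
not tend to infinity. Then each row of the Betti table of $M$ is
eventually periodic.
\end{cor}

\begin{proof}
By Theorem \ref{main}, applied after localizing at the graded maximal
ideal, the total Betti numbers are eventually periodic. Hence the
graded Betti numbers of the twisted modules $(\Omega^nM)(n)$ in
homological degrees $0,\ldots,e$ run through a finite set of tables.
Carry out the construction in the proof of Proposition \ref{space}
with a polynomial ring $Q$ and with all objects graded. Then only
finitely many bigraded vector spaces $W$ occur, and each internal
degree of the bar complex can be treated separately. It follows that
the coarsest topology on $\NN$ making all the functions
$g_{ij}(n)=\beta_{n+i,n+i+j}(M)$ upper semicontinuous is noetherian.
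The map $n\mapsto n+1$ is continuous for it.

Take $T$ as in Lemma \ref{progression}. A progression contained in $T$
is dense, hence irreducible. So we may assume that
$\sum_jg_{ij}(n)=\beta_{n+i}(M)$ is constant on $T$ for each $i\geq0$.
Fix $i$. By irreducibility, the finitely many nonzero functions
$g_{ij}$ attain their minima on $T$ at a common point. Since their sum
is constant, each of them is constant on $T$.
\end{proof}

Once the ranks are known to be periodic, Lemma \ref{progression} can
be applied to the differentials themselves.

\begin{proof}[Proof of Theorem \ref{twist}]
We may assume that $M$ is not free. Let $(F,\partial)$ be its minimal
free resolution, put $\beta_n=\beta_n(M)$, and let $\ell_n$ be the
rank of $\partial_n$ as a $k$-linear map. Then
\begin{equation}\label{ranks}
\ell_n+\ell_{n+1}=\beta_n\dim_kR\quad\text{for } n\geq1 .
\end{equation}
By Theorem \ref{main}, after replacing $M$ with a syzygy we may assume
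that $(\beta_n)$ has an even period $p$. By \eqref{ranks} the numbers
$\delta_n=\ell_{n+p}-\ell_n$ satisfy $\delta_{n+1}=-\delta_n$, and so
$\delta_{n+p}=\delta_n$. As $(\ell_n)$ is bounded, this forces
$\delta_n=0$. Thus $(\ell_n)$ also has period $p$.

For $r\geq1$ let $X_r$ be the variety of tuples $(d_1,\ldots,d_r)$,
where $d_i$ is a $\beta_{i-1}\times\beta_i$ matrix over $R$ of
$k$-rank $\ell_i$, and $d_id_{i+1}=0$ for $i<r$. By \eqref{ranks} the
image of $d_{i+1}$ equals $\kernel d_i$. The connected group
$\Gamma_r=\prod_{i=0}^r\GL_{\beta_i}(R)$ acts on $X_r$ by change of
bases.

The variety $X_{r+1}$ is open in the vector bundle over $X_r$ with
fiber $(\kernel d_r)^{\beta_{r+1}}$. So the projection
$X_{r+1}\to X_r$ is an open map. Since $R$ is local, two surjections
$R^{\beta_{r+1}}\to\kernel d_r$ differ by an automorphism of their
source. Hence the induced map of orbit spaces
$X_{r+1}/\Gamma_{r+1}\to X_r/\Gamma_r$, taken with their quotient
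topologies, is an open embedding. Consequently the topology on $p\NN$
induced by the map
\[
p\NN\longrightarrow X_r/\Gamma_r,\qquad
n\longmapsto[\partial_{n+1},\ldots,\partial_{n+r}],
\]
does not depend on $r$. This topology is noetherian. The map
$n\mapsto n+p$ is continuous for it, being induced by the morphism
$X_{r+p}\to X_r$ that forgets the first $p$ matrices. By Lemma
\ref{progression} there is an irreducible progression
$T=n_0+q\NN\subseteq p\NN$ in which $T+q$ is dense.

Let $Z$ be the set of sequences of matrices obtained by change of
bases from the sequences $(\partial_{n+1},\partial_{n+2},\ldots)$ with
$n\in T$, and let $Z_r$ be its image in $X_r$. The irreducible
components of $Z_r$ are stable under the connected group $\Gamma_r$.
As $T$ is irreducible, so is $Z_r$. Let $D$ be the $k$-algebra of
functions on $Z$ generated by the coordinates of the matrix entries.
It is a domain, because each $Z_r$ is irreducible. Forgetting the
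first $q$ matrices defines a map $Z\to Z$, and its image is dense in
each $Z_r$, because $T+q$ is dense in $T$. This map therefore induces
an injective endomorphism $\sigma$ of $D$.

The tautological matrices $d_i$ have entries in $\m\otimes_kD$, and
they satisfy $d_id_{i+1}=0$ and $d_{i+q}=\sigma(d_i)$. The matrix
$d_i$ has rank $\ell_i$ at every point of $Z$, hence also over $k'$.
So \eqref{ranks} gives (2). Evaluation at the point
$(\partial_{n_0+1},\partial_{n_0+2},\ldots)$ gives (3).
\end{proof}

The following example illustrates Theorem \ref{twist}. It also shows
that in Theorem \ref{main} one can neither replace $k$ by another
module nor drop commutativity. It combines a variant of the rings of
\cite{GP} with Lech's recurrence sequence \cite{Le}. The use of such
rings to produce irregular Tor modules is due to Jorgensen and \c{S}ega
\cite{JS}.

\begin{exam}\label{Lech}
Let $k=\mathbb F_2(u)$, set $(\alpha_1,\alpha_2,\alpha_3)=(1+u,u,1)$,
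and let
\[
R=\frac{k[x_1,x_2,y_1,y_2,y_3]}
{\bigl(x_1^2,\ x_2^2,\ y_iy_j,\ (\alpha_ix_1+x_2)y_i\ :\ 1\leq i,j\leq3\bigr)} .
\]
Then $\m^3=0$, and $\m^2$ has the basis $x_1x_2,x_1y_1,x_1y_2,x_1y_3$.
So $R$ has length $10$, and each of the ideals $(x_1)$ and $(x_2)$ has
length $5$. Hence each of them is its own annihilator. The matrices
\[
\partial_n=\begin{pmatrix}
x_1&\alpha_1^ny_1+\alpha_2^ny_2+\alpha_3^ny_3\\ 0&x_2
\end{pmatr}\end{pmatrix},\qquad n\in\ZZ,
\]
satisfy $\partial_n\partial_{n+1}=0$. The complex they form is an
extension of the two exact complexes given by $x_1$ and $x_2$, and so
it is exact. Thus $M=\coker\partial_1$ has $\beta_n(M)=2$ for all $n$.
Replacing $y_i$ by $s_iy_i$ in $\partial_n$ gives matrices as in
Theorem \ref{twist}, with $D=k[s_1,s_2,s_3]$,
$\sigma(s_i)=\alpha_is_i$ and $q=1$.

Let $N=R/(x_1,x_2,y_1+y_2,y_1+y_3)\cong k[y]/(y^2)$. The only entry of
$\partial_n\otimes N$ that can be nonzero is $((1+u)^n+u^n+1)y$. For
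$n\geq1$ it vanishes exactly when $n$ is a power of $2$. Hence for
$n\geq2$ we have
\[
\dim_k\Tor^R_n(M,N)=
\begin{cases}
3&\text{if $n$ or $n+1$ is a power of $2$,}\\
2&\text{otherwise.}
\end{cases}
\]
This sequence is bounded and satisfies the conclusions of Proposition
\ref{minorant}, but it is not eventually periodic.

Finally, $R$ is a quotient of the triangular matrix algebra
$\Lambda=\left(\begin{smallmatrix}k&N\\0&R\end{smallmatrix}\right)$.
For the two simple right $\Lambda$-modules $S$, the spaces
$\Tor_n^\Lambda(S,M)$ are $\Tor^R_n(k,M)$ and $\Tor^R_{n-1}(N,M)$. So
the Betti numbers of $M$ over $\Lambda$ are bounded and are not
eventually periodic.
\end{exam}

Boundedness enters Section 3 in an essential way, since it places all
the syzygies of $M$ in one noetherian space. Our method therefore does
not settle the following question, to which Theorem \ref{main} gives a
positive answer in the first case.

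\begin{ques}
Suppose that $\beta_n(M)$ is bounded above by a polynomial in $n$. Is
$P_M(t)$ a rational function?
\end{ques}

\end{document}
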